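\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\def\Ric{\operatorname{Ric}}
\def\tr{\operatorname{tr}}
\def\supp{\operatorname{supp}}
\def\p{\partial}
\def\ii{\sqrt{-1}}
\def\ddb{\sqrt{-1}\partial\bar\partial}
\def\e{\epsilon}
\def\C{\mathbb{C}}
\def\cC{\mathcal{C}}

\begin{document}

\title[K\"ahler-Ricci flow under a lower Ricci bound]{Instantaneously complete K\"ahler-Ricci flow under a lower Ricci bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct instantaneously complete K\"ahler-Ricci flows from closed, possibly incomplete or degenerate, initial forms. The reference metric is a complete K\"ahler metric with Ricci curvature bounded below. No bound on its bisectional curvature and no exhaustion function with bounded complex Hessian is needed. In particular, every complete K\"ahler metric with bounded Ricci curvature is the initial value of a complete flow, with a sharp lower bound for the existence time. We also prove convergence to K\"ahler-Einstein metrics. Finally, we show that the upper bound on the initial form cannot be omitted: the theorem of Giesen and Topping for hyperbolic surfaces does not extend to complete K\"ahler-Einstein manifolds of dimension at least three.
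\end{abstract}

\maketitle

\section{Introduction}

This work concerns the existence of the K\"ahler-Ricci flow and of its potential flow on a non-compact manifold, when the curvature tensor is not controlled and the initial data may be incomplete.

We first fix the equations. Let $(M^n,h)$ be a connected Hermitian manifold with K\"ahler form $\theta_0$ and Chern-Ricci form $\Ric(\theta_0)=-\ddb\log\det h$. Given a smooth real $(1,1)$ form $\omega_0\ge0$, put
$$
\alpha(t)=e^{-t}\omega_0-(1-e^{-t})\Ric(\theta_0),\qquad 0\le t\le\infty .
$$
The {\it potential flow} is
\begin{equation}\label{e-MA}
\frac{\p u}{\p t}=\log\frac{(\alpha+\ddb u)^n}{\theta_0^n}-u,\qquad u(0)=0,
\end{equation}
where $\omega(t)=\alpha+\ddb u$ is required to be positive for $t>0$. The corresponding metrics $g(t)$ satisfy
\begin{equation}\label{e-NKRF}
\frac{\p\omega}{\p t}=-\Ric(\omega)-\omega ,
\end{equation}
and they are K\"ahler if $\omega_0$ is closed.

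Giesen and Topping \cite{GT} proved that on a hyperbolic Riemann surface every conformal metric has an instantaneously complete flow, which converges after normalization to the hyperbolic metric. In higher dimensions, following Lott-Zhang \cite{LZ}, Lee-Tam \cite{LT} and Ge-Lin-Shen \cite{GLS}, instantaneously complete solutions of \eqref{e-MA} on $M\times(0,s)$ were obtained by Huang, Lee and Tam \cite[Theorem 1.1]{HLT}; see also Chau-Lee \cite{CL}. In \cite{HLT} the metric $h$ is complete and has all of the following:
\begin{enumerate}
\item an exhaustion function with bounded gradient and complex Hessian;
\item bisectional curvature bounded below;
\item bounded torsion, with bounded $\bar\p$-derivative.
\end{enumerate}
It is also assumed there that $\omega_0\le\theta_0$, that certain derivatives of $\omega_0$ are bounded, and that $\alpha(s)+\ddb f\ge\beta\theta_0$ with $f$ bounded and $\beta>0$.

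Recently Huang and Peng \cite{HP} showed that for {\it uniqueness} in the K\"ahler case, (1)--(3) can be replaced by a lower bound on the Ricci curvature. Our main result is an existence theorem at this level.

\begin{thm}\label{t-main}
Let $(M^n,h)$ be a complete non-compact Hermitian manifold and let $K\ge1$. Assume that {\bf one} of the following holds:
\begin{enumerate}
\item[(I)] $h$ is K\"ahler and $\Ric(\theta_0)\ge-K\theta_0$;
\item[(II)] there is a smooth exhaustion function $\rho$ with $|\p\rho|_h^2+|\ddb\rho|_h\le K$.
\end{enumerate}
Let $\omega_0$ be a smooth closed real $(1,1)$ form such that
\begin{enumerate}
\item[(a)] $0\le\omega_0\le\theta_0$;
\item[(b)] for some $f\in C^\infty(M)\cap L^\infty(M)$, $\beta>0$ and $s\in(0,\infty]$,
$$
\beta\theta_0\le\alpha(s)+\ddb f\le K\theta_0 .
$$
\end{enumerate}
Then \eqref{e-MA} has a smooth solution on $M\times(0,s)$ such that $u(t)\to0$ uniformly as $t\to0$, and $g(t)$ is complete for every $t\in(0,s)$. The solution is smooth up to $t=0$ on the set $\{\omega_0>0\}$.

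In case {\rm(I)}, for each $s_0\in(0,s)$ there is $C$ such that $d_{g(t)}\ge C^{-1}d_h-C$ for all $t\in[s_0,s)$.
\end{thm}

The choice $\omega_0=\theta_0$ extends the K\"ahler case of Shi's existence theorem \cite{Shi} from bounded curvature to bounded Ricci curvature. Nothing is assumed about volumes or the injectivity radius.

\begin{cor}\label{c-Ricci}
Let $\theta_0$ be a complete K\"ahler metric on a non-compact manifold $M$ with $-K\theta_0\le\Ric(\theta_0)\le k\theta_0$, where $k\ge0$. Then $\p_t\omega=-\Ric(\omega)$ has a smooth complete solution on $M\times[0,1/k)$ with $\omega(0)=\theta_0$. Here $1/0=\infty$.
\end{cor}

This solution is unique by \cite{HP}, and $\mathbb P^1\times\C$ shows that the time $1/k$ is optimal. For a K\"ahler metric with bounded Ricci curvature, condition (2) forces the whole curvature tensor to be bounded. So \cite{LT,HLT} give the corollary only in the bounded curvature case.

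\begin{rem}
If $\omega_0$ is closed, the hypotheses of \cite[Theorem 1.1]{HLT} imply (II), (a), and (b) for every $s'<s$: one takes for $f$ the potential at time $s'$ found there. In three respects we do not go as far as one might wish. We need $d\omega_0=0$. We need the upper bound in (b), which is automatic in case (I) if $\ddb f$ is bounded above, and which is not required in \cite{HP}. Finally, we prove that $g(t)$ is complete, but not that it is uniformly equivalent to $h$.
\end{rem}

For the long time behaviour we have:

\begin{thm}\label{t-long}
Suppose that the hypotheses of Theorem \ref{t-main} hold with $s=\infty$. Then $\omega(t)$ converges in $C^\infty_{\rm loc}(M)$, as $t\to\infty$, to a complete K\"ahler metric $\omega_\infty$ with $\Ric(\omega_\infty)=-\omega_\infty$.
\end{thm}

Under bounds on the curvature tensor, results of this kind are due to Cheng-Yau \cite{CY}, Chau \cite{Chau}, Lott-Zhang \cite{LZ} and Huang-Lee-Tam \cite{HLT}. In case (I) with $f=0$, the existence of $\omega_\infty$ is contained in a recent theorem of Yin \cite{Yin} on pinched Ricci curvature, which is proved by elliptic methods and pluricanonical sections.

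In view of \cite{GT}, one would like to omit the bound $\omega_0\le\theta_0$. This is impossible, both here and in \cite{HLT}.

\begin{thm}\label{t-example}
For every $n\ge3$ there is a domain $M\subset\C^n$ with the following properties. It carries a complete K\"ahler-Einstein metric with negative scalar curvature and bounded curvature. It also carries a K\"ahler metric $\omega_0$ which is not the initial value of any instantaneously complete K\"ahler-Ricci flow.
\end{thm}

Flows from positive closed currents, and their uniqueness, are studied in the recent preprint \cite{Cur}. We have seen only excerpts of it, and so cannot compare its hypotheses with ours.

We now describe the proof of Theorem \ref{t-main}. Without (2), the usual global second order estimate is not available. A local estimate requires cut-off functions for the unknown metric. We work on a bounded domain and replace the term $-u$ in \eqref{e-MA} by $-u/a$, where the weight $a$ vanishes on the boundary. The approximating metrics then remain K\"ahler. We deform this problem linearly to the static reference metric. Concavity of $\log\det$ and the Bochner formula show that solutions of the heat equation change little during the deformation, and these solutions give the cut-off functions. The weight must satisfy a complex Hessian bound, which Laplacian comparison does not provide. We obtain it from the same estimate by induction on scales.

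Several ingredients have precedents. A large zeroth order term was used by Berman \cite{Be} to approximate envelopes. Bamler and Zhang \cite{BZ} used the heat equation to control distances and to build cut-off functions along the Ricci flow. Induction on scales over shrinking domains appears in Hochard \cite{Ho} and Simon-Topping \cite{ST}.

Section 2 contains the a priori estimates, and the weights are constructed in Section 3. Theorems \ref{t-main}, \ref{t-long} and \ref{t-example} are proved in Sections 4, 5 and 6. Standard formulas and maximum principles are recalled in two appendices.

\section{A priori estimates for a weighted potential flow}

For a K\"ahler metric $g$ with form $\omega$ we write
$$
|\p\varphi|^2=g^{i\bar j}\varphi_i\varphi_{\bar j},\qquad \Delta=g^{i\bar j}\p_i\p_{\bar j},\qquad \Box=\p_t-\Delta .
$$
Lengths are normalized so that distance functions satisfy $|\p d|=1$. In this section and the next, $\theta$ is a fixed K\"ahler form on $M$. Norms without a subscript refer to the evolving metric.

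Let $D\Subset M$ be open with smooth boundary, and let $\eta>0$. We call $a\in C^\infty(\bar D)$ an {\it $\eta$-weight} for $\theta$ if $0<a\le1$ in $D$, if $\sqrt a$ is a smooth defining function near $\p D$, and if
\begin{equation}\label{e-weight}
\ddb a+\frac1\eta\,\frac{\ii\,\p a\wedge\bar\p a}{a}\le\eta\theta\quad\text{in }D .
\end{equation}
This condition becomes stronger as $\eta$ decreases.

Let $\chi(t)$, $t\in[t_0,t_1]$, be a smooth family of K\"ahler forms on $\bar D$, and let $G\in C^\infty(\bar D)$. We consider
\begin{equation}\label{e-pen}
\dot v=\log\frac{\omega^n}{\theta^n}-G-\frac va,\qquad \omega=\chi+\ddb v,\qquad v(t_0)=v_0 .
\end{equation}

We use scale invariant spaces in the manner of \cite{CY}. Cover $\bar D$ by finitely many charts. About $(z,t)$ take the coordinate cylinder of radius $c\sqrt{a(z)}$ and height $a(z)$, intersected with $\{t_0\le t\le t_1\}$. Here $c$ is so small that $a$ is comparable to $a(z)$ on the cylinder. Let $\cC^k$ be the space of functions whose parabolic H\"older norms of order $k$ are uniformly bounded when these cylinders are rescaled to unit size, and let $\cC^\infty=\bigcap_k\cC^k$.

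We call $v$ {\it admissible} if $v\in a\cC^\infty$ and $\omega$ is bounded below by a positive multiple of $\theta$. Such a function vanishes on $\p D$. The initial value $v_0$ is always taken to be admissible in the same sense.

We assume that for some $\Lambda\ge1$,
\begin{equation}\label{e-data}
\Lambda^{-1}\theta\le\chi\le\theta,\qquad 0\le G\le\Lambda,\qquad -\Lambda a\le v_0\le0 .
\end{equation}
Choose $C_0>0$ with $n\log(r/n)+n+\Lambda\le r/(4\Lambda)+C_0$ for all $r>0$, and set
\begin{gather*}
A=n\log(2\Lambda)+\Lambda+1,\qquad B=2\big(1+A+A^2+(1+2A)C_0\big),\\
\eta(\Lambda)=(12\Lambda B)^{-4}.
\end{gather*}
These constants depend only on $n$ and $\Lambda$. {\it For the rest of this section, $\eta=\eta(\Lambda)$ and $a$ is an $\eta$-weight.}

For an admissible solution of \eqref{e-pen}, put
$$
L=\Box+\frac1a,\qquad \Theta=\tr_\omega\theta,\qquad w=\frac va,\qquad y=|\p\log a| .
$$
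The operator $L$ is the linearization of \eqref{e-pen}. By Lemma \ref{l-max}, it satisfies the maximum principle for bounded functions. Applying $\ddb$ to \eqref{e-pen} gives
\begin{equation}\label{e-T}
T:=\p_t\omega+\Ric(\omega)=\dot\chi+\Ric(\theta)-\ddb G-\ddb w .
\end{equation}

\subsection{Estimates for $v$, and solvability}

\begin{lma}\label{l-V}
An admissible solution satisfies $-Aa\le v\le0$ and
\begin{equation}\label{e-boxv}
\Box v\ge\frac{3}{4\Lambda}\Theta-C_0 .
\end{equation}
The function $V=Ba+v-v^2/a$ satisfies $Ba/2\le V\le Ba$ and
\begin{equation}\label{e-LV}
LV\ge1+\frac{\Theta}{2\Lambda}+2a|\p w|^2+\frac B\eta\,ay^2 .
\end{equation}
\end{lma}

\begin{proof}
At a positive maximum of $v$ we would have $\omega\le\theta$, and hence $0\le\dot v\le-v/a<0$. At a negative minimum of $v+Aa$ we would have $\omega\ge\chi-A\eta\theta\ge\theta/(2\Lambda)$, and hence
$$
0\ge\dot v\ge-n\log(2\Lambda)-\Lambda+A>0 .
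$$
Thus $-A\le w\le0$, and the bounds for $V$ follow.

Next,
$$
\Box v=\log\frac{\omega^n}{\theta^n}-G-w-n+\tr_\omega\chi\ge-n\log\frac\Theta n-\Lambda-n+\frac\Theta\Lambda ,
$$
which gives \eqref{e-boxv}. By the chain rule,
$$
\Box V=(1-2w)\Box v+(B+w^2)\Box a+2a|\p w|^2 .
$$
Here $1\le1-2w\le1+2A$ and $B\le B+w^2\le2B$. By \eqref{e-weight}, $\Box a\ge-\eta\Theta+\eta^{-1}ay^2$. Since $2B\eta\le1/(4\Lambda)$ and $V/a\ge1+(1+2A)C_0$, we obtain \eqref{e-LV}.
\end{proof}

For $\lambda\in[0,1]$, consider \eqref{e-pen} with $(\chi,G,v_0)$ replaced by
\begin{equation}\label{e-path}
\big((1-\lambda)\theta+\lambda\chi,\ \lambda G,\ \lambda v_0\big).
\end{equation}
These data again satisfy \eqref{e-data}. For $\lambda=0$ the solution is $v=0$, $\omega=\theta$.

\begin{lma}\label{l-solve}
For each $\lambda\in[0,1]$ there is a unique admissible solution $v_\lambda$, and it depends smoothly on $\lambda$ in $a\cC^{5/2}$. For each of these solutions, the problem $L\varphi=\psi$ with $\psi\in\cC^{1/2}$ and initial value in $a\cC^{5/2}$ has a unique solution $\varphi\in a\cC^{5/2}$.
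\end{lma}

\begin{proof}
Uniqueness follows from the maximum principle, because all the functions concerned vanish on $\p D$.

Given an admissible solution, solve the linear problem on an exhaustion of $D$, using the initial value as boundary value. By \eqref{e-LV}, these solutions are bounded by a fixed multiple of $V$. The Schauder estimates on the rescaled cylinders give a limit in $a\cC^{5/2}$. The implicit function theorem and the higher Schauder estimates now show that the set of $\lambda$ for which $v_\lambda$ exists is open, and that $v_\lambda$ depends smoothly on $\lambda$.

It remains to prove that this set is closed. In the rest of the proof, constants may depend on $D$, $a$ and all the data, but not on $\lambda$.

We have $|L\dot v|=\lambda|\tr_\omega\dot\chi|\le C\,LV$, and $\dot v(t_0)$ is uniformly bounded. Hence $|\dot v|\le C$, and so $|\log(\omega^n/\theta^n)|\le C$.

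Let $\Upsilon=\tr_\theta\omega$ and $\mathfrak M=1+\sup\Upsilon<\infty$. Then $|\Delta_\theta v|\le C\mathfrak M$ and $|v|\le Aa$. The interior gradient estimate for $\Delta_\theta$, on balls of radius $c\sqrt{a/\mathfrak M}$, gives $|\p v|_\theta\le C\sqrt{a\mathfrak M}$. Since $|\p a|_\theta\le C\sqrt a$, it follows from \eqref{e-T} that
$$
a\tr_\theta T\le-\Upsilon+C_1\sqrt{\mathfrak M}.
$$
By \eqref{e-AY} and \eqref{e-boxv}, there are $C_2,C_3$ such that $H=\log\Upsilon-C_2v-C_3t$ satisfies
$$
\Box H\le-\frac1{2a}\qquad\text{wherever }\Upsilon\ge2C_1\sqrt{\mathfrak M}.
$$
For the given solution, $a\,\Box\log a$ is bounded. So for small $\e>0$, the maximum of $H+\e\log a$ is attained either at $t=t_0$ or at a point where $\Upsilon<2C_1\sqrt{\mathfrak M}$. Letting $\e\to0$, we get $\mathfrak M\le C\sqrt{\mathfrak M}$.

Thus $C^{-1}\theta\le\omega\le C\theta$, and $w$ is uniformly Lipschitz on the rescaled cylinders. The parabolic Evans-Krylov estimate (see \cite{Chu}) and the Schauder estimates, which hold up to $t=t_0$ for smooth initial values, bound $v_\lambda$ in every $a\cC^k$. This proves closedness.
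\end{proof}

\subsection{Estimates for the heat equation}

Let $\xi\in C_c^\infty(M)$ and $\delta>0$ satisfy
$$
0\le\xi\le1,\qquad\supp\xi\subset\{a=1\},\qquad|\p\xi|_\theta\le\delta .
$$
Put $\tau=1-e^{t_0-t}$, so that $\dot\tau+\tau=1$. Let $F\in a\cC^\infty$ be the solution of
\begin{equation}\label{e-F}
LF=\xi,\qquad F(t_0)=0 .
\end{equation}
Then $0\le F\le\tau$. We shall compare $F$ with $\tau\xi$ under the further assumption
\begin{equation}\label{e-twist}
\dot\chi+\chi+\Ric(\theta)-\ddb G\ge-\eta\theta .
\end{equation}

\begin{lma}\label{l-grad}
Assume \eqref{e-twist}, and let $E$ be a constant with $|F-\tau\xi|\le Ea$. Put $P=|\p F|^2$ and $\mu^2=\eta^{-1}\delta^2+\eta^{1/2}E^2$. Then
$$
P\le2\mu^2V,\qquad L(2\mu^2V-P)\ge|\ddb F|^2 .
$$
\end{lma}

\begin{proof}
Let $X$ be the $(1,0)$ gradient of $F$. From $v=aw$ we get
$$
a\,\ddb w=\omega-\chi-w\,\ddb a-\ii(\p w\wedge\bar\p a+\p a\wedge\bar\p w).
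$$
We have $-w\,\ddb a\le A\eta\theta$, $\chi-\chi/a\le0$ and $\theta\le\Theta\omega$. So \eqref{e-T} and \eqref{e-twist} give
$$
-T(X,\bar X)\le\Big(\frac1a+\frac{(1+A)\eta\Theta}{a}+2|\p w|\,y\Big)P .
$$
Where $y\ne0$ we have $a<1$, hence $\xi=0$ and $F\le Ea$. Since $\Box F=\xi-F/a$,
\begin{align*}
2\operatorname{Re}\langle\p\Box F,\p F\rangle
&\le2\delta\sqrt{\Theta P}-\frac{2P}a+2Ey\sqrt P\\
&\le\Big(\eta\Theta-\frac2a+\eta^{-1/2}y^2\Big)P+\mu^2 .
\end{align*}
The Bochner formula \eqref{e-Bochner} now gives $LP\le-|\ddb F|^2+\mathcal KP+\mu^2$, where
$$
\mathcal K=\frac{(2+A)\eta\Theta}a+2|\p w|\,y+\eta^{-1/2}y^2 .
$$
By $V\le Ba$, the choice of $\eta$ and \eqref{e-LV},
$$
V\mathcal K\le B(2+A)\eta\Theta+a|\p w|^2+(B^2+B\eta^{-1/2})ay^2\le\tfrac12LV .
$$
The number $S=\sup P/V$ is finite, because $F\in a\cC^\infty$. As $LV\ge1$, we have shown that
\begin{equation}\label{e-LP}
LP\le-|\ddb F|^2+\Big(\frac S2+\mu^2\Big)LV .
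\end{equation}
Since $P(t_0)=0$, the maximum principle gives $S\le S/2+\mu^2$. So $S\le2\mu^2$, and inserting this in \eqref{e-LP} proves the second assertion.
\end{proof}

The next estimate is the main one. Its constant does not depend on $D$, on $t_1-t_0$, or on the curvature tensor of $\theta$.

\begin{prop}\label{p-key}
Suppose that $\theta$ is complete, that $\Ric(\theta)\ge-\theta$, and that \eqref{e-twist} holds. Let $F_\lambda$ be the solution of \eqref{e-F} for the metrics $\omega_\lambda$ of Lemma \ref{l-solve}. Then there is $C=C(n,\Lambda)$ such that for all $\lambda\in[0,1]$,
\begin{equation}\label{e-key}
|F_\lambda-\tau\xi|\le C\delta,\qquad|\p F_\lambda|_{\omega_\lambda}\le C\delta .
\end{equation}
\end{prop}

\begin{proof}
Since $\theta+\Ric(\theta)\ge0$, all the data \eqref{e-path} satisfy \eqref{e-twist}. Let $E$ be the supremum of $|F_\lambda-\tau\xi|/a$ over space, time and $\lambda$. It is finite, because $0\le F_\lambda\le V$ and $0\le\xi\le a$. Define $\mu$ from this $E$ as in Lemma \ref{l-grad}.

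\smallskip
\noindent{\it Step 1: $\lambda=0$.} Here $\omega=\theta$ and $V=Ba$. Fix $z\in D$ and let $\varrho=(1+d_\theta(z,\cdot)^2)^{1/2}$. By Laplacian comparison, $\Delta\varrho\le c_n$ in the barrier sense. Put
$$
U^\pm=\tau\big(\xi(z)\pm\delta(\varrho+c_n)\big).
$$
Then $U^+\ge0$ everywhere, and $U^-\le\tau\xi=0$ where $a<1$. Hence $LU^-\le\xi\le LU^+$, and $U^-\le F_0\le U^+$ by the maximum principle. Evaluating at $z$, we get $|F_0-\tau\xi|\le(1+c_n)\delta$.

On $\{a<1\}$ we have $LF_0=0$, and there we compare $F_0$ with the supersolution $(1+c_n)\delta a$. It follows that
\begin{equation}\label{e-F0}
|F_0-\tau\xi|\le(1+c_n)\delta a\quad\text{on }D\times[t_0,t_1].
\end{equation}

\smallskip
\noindent{\it Step 2: variation in $\lambda$.} Let a prime denote $\p/\p\lambda$, and put $q=v'$ and $Z=-v''$. Differentiating the equations gives
\begin{alignat*}{2}
Lq&=\tr_\omega(\chi-\theta)-G,&\qquad q(t_0)&=v_0,\\
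LZ&=|\omega'|^2,& Z(t_0)&=0,\\
LF'&=-\langle\omega',\ddb F\rangle,& F'(t_0)&=0 .
\end{alignat*}
In the first line $v_0$ is the initial value in \eqref{e-pen}. Since $|Lq|\le\Theta+\Lambda\le2\Lambda\,LV$, we have $|q|\le2\Lambda V\le2\Lambda Ba$. Therefore, at each point,
$$
\int_0^\lambda Z\,d\lambda=q|_0-q|_\lambda\le4\Lambda Ba .
$$
By Lemma \ref{l-grad},
$$
|LF'|\le\mu|\omega'|^2+\mu^{-1}|\ddb F|^2\le L\big(\mu Z+2\mu V-\mu^{-1}P\big).
$$
The maximum principle gives $|F'|\le\mu(Z+2Ba)$. Integrating in $\lambda$, we obtain
$$
|F_\lambda-F_0|\le6\Lambda B\mu a=\tfrac12\eta^{-1/4}\mu a .
$$
Together with \eqref{e-F0} and $\mu\le\eta^{-1/2}\delta+\eta^{1/4}E$, this yields
$$
E\le(1+c_n)\delta+\tfrac12\eta^{-3/4}\delta+\tfrac12E .
$$
So $E\le C\delta$ and $\mu\le C\delta$. The gradient bound follows from Lemma \ref{l-grad}.
\end{proof}

\section{Existence of weights}

\begin{prop}\label{p-weights}
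Let $(M,\theta)$ be a complete non-compact K\"ahler manifold with Ricci curvature bounded below. For every $\eta>0$ and every compact set, there is an $\eta$-weight which equals $1$ on that set.
\end{prop}

Let $\eta_0=\eta(1)$, and define $\nu>1$ by $\nu^4=1+\eta_0/2$. Both numbers depend only on $n$. We first show that a weight allows us to improve a complex Hessian bound by the factor $\nu^2$.

\begin{lma}\label{l-improve}
Let $\theta$ be complete with $\Ric(\theta)\ge-\frac12\eta_0\theta$. Let $a$ be an $\eta_0$-weight on $D$, and let $\xi,\delta$ be as in Section {\rm2.2}. Suppose that $\psi\in C^\infty(\bar D)$ and $\e\ge0$ satisfy
$$
0\le\psi\le1,\qquad\ddb\psi\le\nu^4\theta,\qquad|\psi-\xi|\le\e .
$$
Then there is $\tilde\psi\in C^\infty(D)$ with
$$
0\le\tilde\psi\le1,\qquad\ddb\tilde\psi\le\nu^2\theta,\qquad|\tilde\psi-\xi|\le\e+C_*\delta ,
$$
where $C_*$ depends only on $n$.
\end{lma}

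\begin{proof}
Take $\chi=\theta$, $G=\psi$, zero initial value and $t_0=0$. Choose $t_1$ with $\tau(t_1)=\nu^{-2}$. Then \eqref{e-data} and \eqref{e-twist} hold with $\Lambda=1$.

Along the path \eqref{e-path}, the function $q=\p_\lambda v_\lambda$ satisfies
$$
|L(q+F_\lambda)|=|\xi-\psi|\le L(\e\tau).
$$
So $|q+F_\lambda|\le\e\tau$. By Proposition \ref{p-key} and integration in $\lambda$, the solution $v$ at $\lambda=1$ satisfies $|v+\tau\xi|\le\e\tau+C\delta$.

Also $-\tau\le v\le0$, because $-\tau$ is a subsolution of \eqref{e-pen}. Since $\theta+\ddb v>0$, the function $\tilde\psi=-\nu^2v(t_1)$ has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-weights}]
For $c\ge1$, an $\eta$-weight for $c\theta$ is a $c\eta$-weight for $\theta$. So we may assume that $\Ric(\theta)\ge-\frac12\eta_0\theta$ and $\eta\le\eta_0$.

Let $d$ be the distance from a fixed point, and fix $R>0$. Constants $N=N(n)$ and $W=W(n,\eta)$ will be chosen below, in this order. For $k\ge0$ put
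$$
\theta_k=\nu^{2k}\theta,\qquad R_k=R+W\sum_{0\le i<k}\nu^{-i},\qquad U_k=\{d<R_k\}.
$$
(In this proof $\theta_0$ means $\theta$.) All the $U_k$ lie in one compact set. We prove the following two statements by {\it downward} induction on $k$.
\begin{itemize}
\item[$(P_k)$] For each $\xi\in C_c^\infty(U_k)$ with $0\le\xi\le1$, there is $\psi\in C^\infty(U_k)$ with
$$
0\le\psi\le1,\qquad\ddb\psi\le\nu^2\theta_k,\qquad|\psi-\xi|\le N\sup|\p\xi|_{\theta_k}.
$$
\item[$(W_k)$] There is an $\eta$-weight for $\theta_k$, with domain $D\Subset U_{k+1}$, which equals $1$ on $U_k$.
\end{itemize}
Since $R$ is arbitrary, $(W_0)$ proves the proposition.

\smallskip
\noindent{\it Step 1: $(P_k)$ holds for all large $k$.} For all sufficiently small $r$, the set $\bigcup_kU_k$ has a partition of unity $\{\varphi_i\}$ subordinate to balls $B(z_i,2r)$, with $\sum_i|\ddb\varphi_i|_\theta\le c_n^2r^{-2}$. How small $r$ must be depends on the compact set, but $c_n$ does not. Take $r=c_n\nu^{-k}$ and $\psi=\sum_i\xi(z_i)\varphi_i$. This works if $N\ge2c_n$.

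\smallskip
\noindent{\it Step 2: $(P_{k+1})$ and $(W_k)$ imply $(P_k)$.} Let $\delta=\sup|\p\xi|_{\theta_k}$. By $(P_{k+1})$, Lemma \ref{l-improve} applies to $\theta_k$ with $\e=N\delta/\nu$. It gives $(P_k)$, provided $N/\nu+C_*\le N$. We now fix $N$ satisfying this condition and that of Step 1.

\smallskip
\noindent{\it Step 3: the statements $(P_l)$, $l>k$, imply $(W_k)$.} After rescaling we may suppose that $k=0$. Let $p=1+1/\eta$. For $\sigma=a^p$, condition \eqref{e-weight} reads $\ddb\sigma\le p\eta\,\sigma^{1-1/p}\theta$. So it is enough to arrange that
\begin{equation}\label{e-sigma}
\ddb\sigma\le\sigma^{1-1/p}\theta .
\end{equation}
Define
$$
b_j=(15/16)^j,\qquad r_j=b_j^{1/(2p)},\qquad d_0=R,\qquad d_{j+1}=d_j+20Nr_j .
$$
Let $d_\infty=\lim d_j$ and $W=1+20N\sum_jr_j$, so that $R_1=d_\infty+1$.

For $j\ge1$, choose a cut-off function equal to $1$ on $\{d\le d_j\}$ and to $0$ on $\{d\ge d_{j+1}\}$, with gradient at most $(10Nr_j)^{-1}$. Apply $(P_l)$ to it, where $l\ge1$ is determined by $\nu^{-l}<r_j\le\nu^{1-l}$. We obtain a smooth function $\psi_j:U_1\to[0,1]$ such that $\ddb\psi_j\le2r_j^{-2}\theta$ and
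$$
\psi_j\ge\tfrac9{10}\ \text{ on }\{d\le d_j\},\qquad\psi_j\le\tfrac1{10}\ \text{ on }\{d\ge d_{j+1}\}.
$$
Put $\sigma_0=1$ and $\sigma_j=b_j(1+\psi_j/4)$. Then
\begin{equation}\label{e-sigmaj}
\ddb\sigma_j\le\tfrac12\sigma_j^{1-1/p}\theta .
\end{equation}
Moreover $\sigma_j>\sigma_{j-1}$ on $\{d=d_j\}$, because $\frac{15}{16}\cdot\frac{49}{40}>\frac{41}{40}$.

Choose a smoothly bounded $D$ with $\{d\le d_\infty\}\subset D\Subset U_1$, and a defining function $\varrho$ which is positive in $D$. For small $c>0$, the function $\sigma_\infty=(c\varrho)^{2p}$ also satisfies \eqref{e-sigmaj}. Next choose $J$ so large that $\sigma_\infty>\sigma_J$ on $\{d=d_\infty\}$.

At a point $z\in D$, let $\sigma(z)$ be the regularized minimum, with parameter $\e$, of $\sigma_0$ and of those $\sigma_j(z)$, $j\in\{1,\dots,J,\infty\}$, for which $d(z)\ge d_j$. Recall from \cite[Lemma I.5.18]{De} that the regularized minimum is smooth, concave and nondecreasing, commutes with the addition of constants, and lies between $\min-\e$ and $\min$. An entry which exceeds the minimum by $2\e$ can be omitted.

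For small $\e$, each $\sigma_j$ can therefore be omitted near $\{d=d_j\}$. So $\sigma$ is smooth, $0<\sigma\le1$, $\sigma=1$ on $U_0$, and $\sigma=\sigma_\infty$ near $\p D$. At each point, $\ddb\sigma$ is at most a convex combination of the forms $\ddb\sigma_j$ of the remaining entries. These entries satisfy $\sigma_j\le2\sigma$ if $\e$ is small compared with $b_J$. Hence \eqref{e-sigmaj} implies \eqref{e-sigma}, and $a=\sigma^{1/p}$ is the required weight.
\end{proof}

\section{Short time existence for the potential flow and the K\"ahler-Ricci flow}

Assume the hypotheses of Theorem \ref{t-main}. In case (I) let $\theta=K\theta_0$, so that $\Ric(\theta)\ge-\theta$. In case (II) let $\theta=\omega_0+\alpha(s)+\ddb f$. In both cases $\theta$ is K\"ahler and uniformly equivalent to $\theta_0$. With $c(t)=(1-e^{-t})/(1-e^{-s})$, put
\begin{align*}
\chi&=\alpha+c\,\ddb f=(1-c)\,\omega_0+c\,\big(\alpha(s)+\ddb f\big),\\
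G&=\frac f{1-e^{-s}}-\log\frac{\theta^n}{\theta_0^n}+b ,
\end{align*}
where the constant $b$ is chosen so that $G\ge0$. Write $\bar t=\min\{t,1\}$. There is $\gamma\in(0,1)$ such that on $M\times(0,s)$,
$$
\gamma\bar t\,\theta\le\chi\le\theta,\qquad\dot\chi\le\gamma^{-1}\theta,\qquad0\le G\le\gamma^{-1}.
$$
A direct computation gives
\begin{equation}\label{e-notwist}
\dot\chi+\chi+\Ric(\theta)-\ddb G=0 .
\end{equation}
Where $a=1$, the substitution $u=v+cf+(1-e^{-t})b$ turns the equation in \eqref{e-pen} into that in \eqref{e-MA}.

For every $\eta>0$ there is an $\eta$-weight which equals $1$ on a given compact set. In case (I) this is Proposition \ref{p-weights}. In case (II), take $a=\phi(\rho/R)^2$ on $\{\rho<R\}$. Here $R$ is a large regular value of $\rho$, and $\phi$ is smooth and nonincreasing, with $\phi=1$ on $(-\infty,\frac12]$ and $\phi(r)=1-r$ near $r=1$.

Choose $\eta_j$-weights $a_j$ on domains $D_j$, with $\eta_j\le\min\{j^{-3},\eta(j/\gamma)\}$, such that each compact set lies in $\{a_j=1\}$ for large $j$. By Lemma \ref{l-solve}, equation \eqref{e-pen} with weight $a_j$ has a solution $v_j$ on $D_j\times[1/j,s)$ with $v_j(1/j)=0$. It is admissible on compact time intervals. Let $\omega_j=\chi+\ddb v_j$. In what follows $j$ is large, and all constants are independent of $j$.

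\begin{lma}\label{l-C0}
There are a bounded function $m(t)$, with $m(t)\to0$ as $t\to0$, and a constant $C_2$ such that
$$
-m(t)\le v_j\le0,\qquad v_j\ge-C_2(1+t^{-1})a_j .
$$
\end{lma}

\begin{proof}
The upper bound is in Lemma \ref{l-V}. Let $\ell(t)=\gamma^{-1}-n\log(\gamma\bar t)$, and let $m$ solve $\dot m+m=\ell$, $m(0)=0$. Then $0\le m\le C_1$. At a negative minimum of $v_j+m$ we would have $-\dot m\ge\dot v_j>-\ell+m$, which is impossible.

Suppose that $v_j+C_2(1+t^{-1})a_j$ has a negative minimum. At that point $C_2(1+t^{-1})a_j\le C_1$, and so $\dot v_j\le C_2a_j/t^2\le C_1/t$. Also $\omega_j\ge\frac12\gamma\bar t\,\theta$ there for large $j$, since $\eta_j\le j^{-3}$ and $t\ge1/j$. The equation then gives
$$
C_1/t\ge-\ell(t)-n\log2+C_2(1+t^{-1}).
$$
This is false if $C_2$ is large in terms of $n$, $\gamma$ and $C_1$.
\end{proof}

Fix $s_0\in(0,s)$, and let $t_0=s_0/2$, $\tau=1-e^{t_0-t}$ and $\tau_0=\tau(s_0)$. By Lemma \ref{l-C0} and \eqref{e-notwist}, conditions \eqref{e-data} and \eqref{e-twist} hold on $[t_0,s)$, with initial value $v_j(t_0)$ and with $\Lambda$ independent of $j$. For large $j$, the function $a_j$ is an $\eta(\Lambda)$-weight.

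Given a compact set and $\delta>0$, choose $\xi\in C_c^\infty(M)$ which equals $1$ on that set and satisfies $0\le\xi\le1$ and $|\p\xi|_\theta\le\delta$. In case (II) we take a function of $\rho/R$ with $R$ large, so that also $-\delta\theta\le\ddb\xi\le\delta\theta$. Let $F_j$ solve \eqref{e-F} for $\omega_j$. Then
\begin{equation}\label{e-Fj}
|F_j-\tau\xi|\le C_3\delta,\qquad|\p F_j|\le C_3\delta\qquad\text{on }D_j\times[t_0,s),
\end{equation}
with $C_3=C_3(n,\Lambda)$. In case (I) this is Proposition \ref{p-key}. In case (II) we have
$$
|L(F_j-\tau\xi)|=\tau|\Delta\xi|\le\delta\Theta\le2\Lambda\delta\,LV .
$$
So $|F_j-\tau\xi|\le2\Lambda B\delta a_j$, and Lemma \ref{l-grad} gives the gradient bound.

\begin{lma}\label{l-C2}
We have $\dot v_j\le C$ on $D_j\times[s_0,s)$. For each compact set $\Omega\subset M$ there is $C_\Omega$ such that
$$
C_\Omega^{-1}\theta\le\omega_j\le C_\Omega\theta\quad\text{on }\Omega\times[s_0,s).
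$$
\end{lma}

\begin{proof}
We omit the index $j$. Let $N=\Lambda/\gamma$ and $H=\tau\dot v-Nv$. We have $L\dot v=\tr_\omega\dot\chi$, $Lv=\dot v-n+\tr_\omega\chi+w$ and $\tau\dot\chi\le N\chi$. Hence
$$
LH\le(\dot\tau-N)\dot v+N(n+A).
$$
Where $H>N(n+A)$ we have $\dot v>0$, and so $L\big(H-N(n+A)\big)\le0$ there. Since $H\le NA$ at $t=t_0$, Lemma \ref{l-max} gives $\tau\dot v\le H\le N(n+A)$. In particular $\omega^n\le C\theta^n$ for $t\ge s_0$.

Take $\xi=1$ on $\Omega$, with $C_3\delta\le\tau_0/10$. Let $\zeta=\phi(F/\tau_0)$, where now $\phi:\mathbb R\to[0,1]$ is smooth, vanishes on $(-\infty,\frac14]$ and equals $1$ on $[\frac34,\infty)$. By \eqref{e-Fj}, $\zeta$ vanishes outside $\supp\xi$ and at $t=t_0$, and $\zeta=1$ on $\Omega\times[s_0,s)$. Since $\Box F=\xi-F$ on $\supp\xi$, we also have $|\p\zeta|+|\Box\zeta|\le C$.

Near the compact set $\supp\xi$, the metric $\omega$ solves \eqref{e-NKRF} and the curvature of $\theta$ is bounded. By \eqref{e-CL} and \eqref{e-boxv}, for $N'$ large,
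$$
\Box\big(\log(\zeta^2\Theta)-N'v\big)\le-\Theta+C\zeta^{-2}\quad\text{where }\zeta>0 .
$$
At a maximum point over $[t_0,t_1]$ we get $\zeta^2\Theta\le C$, with $C$ independent of $t_1<s$. As $v$ is bounded, $\zeta^2\Theta\le C$ everywhere. This is the lower bound for $\omega$. The upper bound follows from $\omega^n\le C\theta^n$.
\end{proof}

The behaviour as $t\to0$ is a local question. The next lemma does not use closedness, so it also removes the K\"ahler assumptions from \cite[Theorem 1.2]{HLT}.

\begin{lma}\label{l-initial}
Let $u$ be a smooth solution of \eqref{e-MA} for $t>0$, with $u\to0$ locally uniformly as $t\to0$. Then $u$ is smooth up to $t=0$ on $\{\omega_0>0\}$.
\end{lma}

\begin{proof}
We use Wang's parabolic version \cite[Theorem 1.1]{Wa} of Savin's small perturbation theorem, which is as follows. Let $\varphi_t=\mathcal F(D^2\varphi,D\varphi,\varphi,z,t)$ be an equation on a parabolic cylinder. Suppose that $0$ is a solution, and that $\mathcal F$ is smooth and uniformly elliptic near the jets of $0$. Then every viscosity solution with $|\varphi|\le\mu_0$ is $C^{2,1/2}$ on the half cylinder, with jets in that neighbourhood. Here $\mu_0>0$ depends only on the cylinder, the neighbourhood and the bounds for $\mathcal F$.

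Near a point where $\omega_0>0$, equation \eqref{e-MA} has a solution $\hat u$ for a short time which is smooth up to $t=0$. To see this, extend the local data to a torus. Extend $\hat u$ smoothly to small negative times, and let $\hat\omega=\alpha+\ddb\hat u$.

Set $\varphi=u-\hat u$ for $t>0$ and $\varphi=0$ for $t\le0$. This is a continuous viscosity solution of
$$
\varphi_t=\log\frac{(\hat\omega+\ddb\varphi)^n}{\hat\omega^n}-\varphi .
$$
Take a cylinder of fixed small size with top at $t=\e$. On it $\sup|\varphi|\to0$ as $\e\to0$, so Wang's theorem applies for small $\e>0$. By the Schauder estimates, $\varphi$ is then smooth across $t=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
By Lemmas \ref{l-C0} and \ref{l-C2} and the interior Evans-Krylov and Schauder estimates, a subsequence of $v_j$ converges in $C^\infty_{\rm loc}(M\times(0,s))$. The limit $v$ satisfies $-m(t)\le v\le0$. Hence $u=v+cf+(1-e^{-t})b$ solves \eqref{e-MA} and tends to $0$ uniformly as $t\to0$. Lemma \ref{l-initial} gives smoothness up to $t=0$ on $\{\omega_0>0\}$.

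Let $t\ge s_0$, and consider a curve from a point where $\xi=1$ to a point where $\xi=0$. It lies in $D_j$ for large $j$. By \eqref{e-Fj}, its length with respect to $\omega_j(t)$, and hence with respect to $\omega(t)$, is at least
\begin{equation}\label{e-length}
\frac{\tau_0}{C_3\delta}-2 .
\end{equation}
Since $\delta$ is arbitrary and $\xi$ has compact support, every divergent curve has infinite length. So $g(t)$ is complete.

In case (I), given $z\ne z'$, we can choose $\xi(z)=1$, $\xi(z')=0$ and $\delta=2/d_\theta(z,z')$. Then \eqref{e-length} is the distance estimate.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-Ricci}]
For $\omega_0=\theta_0$ we have $\alpha(s)=e^{-s}\big(\theta_0-(e^s-1)\Ric(\theta_0)\big)$. So (b) holds with $f=0$ whenever $e^s-1<1/k$. The family $(1+t)\,\omega(\log(1+t))$ solves the unnormalized flow on $[0,e^s-1)$. Under the present hypotheses, two smooth complete flows from $\theta_0$ agree for $t<1/k$ by \cite[Corollary 1.2]{HP}. Hence the solutions for different $s$ fit together.
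\end{proof}

\section{Long time behaviour and convergence}

\begin{proof}[Proof of Theorem \ref{t-long}]
Let $s=\infty$. By Lemmas \ref{l-C0} and \ref{l-C2}, $u$ is bounded and $\dot u(1)\le C$. Moreover, on $\Omega\times[1,\infty)$ with $\Omega$ compact, $\omega$ is uniformly equivalent to $\theta$ and all derivatives of $u$ are bounded.

Since the flow is complete, Lemma \ref{l-Chen}(i) applies to its unnormalized form. For the scalar curvature $R$ of $\omega(t)$, it gives
$$
\ddot u+\dot u=-R-n\le\frac n{e^t-1}.
$$
Thus $\p_t(e^t\dot u)\le2n$ and $\dot u\le Cte^{-t}$ for $t\ge1$. So $u+C(1+t)e^{-t}$ is nonincreasing and bounded.

By the local estimates, $u$ converges in $C^\infty_{\rm loc}$ to a function $u_\infty$, and $\dot u\to0$. The K\"ahler form $\omega_\infty=-\Ric(\theta_0)+\ddb u_\infty$ satisfies $\omega_\infty^n=e^{u_\infty}\theta_0^n$. Hence $\Ric(\omega_\infty)=-\omega_\infty$. The bound \eqref{e-length} is uniform in $t\ge s_0$, so $\omega_\infty$ is complete.
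\end{proof}

\section{Non-existence for unbounded initial data}

In this section we use the unnormalized flow. Flows are smooth up to $t=0$, which by Lemma \ref{l-initial} is no restriction on solutions of \eqref{e-MA} with $\omega_0>0$. We first show that the flow cannot push a subvariety of codimension two to infinity.

\begin{lma}\label{l-remove}
Let $N\subset\C^2_y\times\C^{n-2}_z$ be a domain which meets $\{y=0\}$, and let $M=N\setminus\{y=0\}$. Let $\omega_0$ be a complete K\"ahler metric on $N$ with bounded curvature. Then there is no instantaneously complete flow on $M$ starting from $\omega_0|_M$.
\end{lma}

\begin{proof}
By \cite{Shi}, there is a flow $\omega_N(t)$ on $N\times[0,S]$ starting from $\omega_0$, with bounded curvature. Also, $N$ has an exhaustion function with bounded gradient and Hessian.

Suppose that $\omega(t)$ is an instantaneously complete flow on $M\times[0,S]$ starting from $\omega_0$, after decreasing $S$ if necessary. Put $\varphi=\int_0^t\log(\omega^n/\omega_N^n)\,dt$, so that $\omega=\omega_N+\ddb\varphi$. We show that $\varphi=0$. This is a contradiction, because $\omega_N(t)$ is incomplete on $M$.

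\smallskip
\noindent{\it Upper bound.} Locally on $N$, the function $\varphi+C|y|^2$ is plurisubharmonic in $y$ for $y\ne0$. Each point with $0<|y|<r$ lies on a flat disc in $\{z=\text{const}\}$ which avoids $y=0$ and has boundary in $\{|y|=r\}$. So $\varphi$ is locally bounded above near $\{y=0\}$, uniformly in $t$.

Fix a point of $M$ and $\e>0$. Choose a cut-off function $0\le\zeta\le1$ on $N$ which equals $1$ at that point and satisfies $|\p\zeta|^2_{\omega_N}+|\Delta_{\omega_N}\zeta|\le\kappa$, where $2nS\kappa<\e$. Choose $C$ with $\log|y|^2\le C$ on $\supp\zeta$. Suppose that for some $\e'>0$ the function
$$
\varphi+\e'(\log|y|^2-C)-t(\e-2n\log\zeta)
$$
is positive somewhere on $\{\zeta>0\}$. Then it has a positive maximum, at a point with $t>0$, $\zeta>0$ and $y\ne0$. Since $\log|y|^2$ is plurisubharmonic, $\Delta_{\omega_N}\varphi\le2nS\kappa\zeta^{-2}$ there. Hence
$$
\e-2n\log\zeta\le\dot\varphi\le n\log(1+2S\kappa\zeta^{-2})\le2nS\kappa-2n\log\zeta ,
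$$
which is impossible. Letting $\e'\to0$ and then $\e\to0$, we get $\varphi\le0$.

\smallskip
\noindent{\it Lower bound.} We argue as in \cite{HP}. By Lemma \ref{l-Chen}(i), $t\ddot\varphi\le C_1$. So $\psi=-\varphi$ satisfies $\dot\psi\ge\psi/t-C_1$. With respect to $\omega(t)$,
$$
\Box\psi=\dot\psi+n-\tr_\omega\omega_N\le\dot\psi+n-ne^{\dot\psi/n}\le-\frac{\max\{\dot\psi,0\}^2}{2n}.
$$
Fix $t_1\in(0,S]$. On $[t_1/2,t_1]$, the function $\tilde\psi=\psi-C_1t_1$ satisfies $\Box\tilde\psi\le-\tilde\psi^2/(2nt_1^2)$ where it is positive. Lemma \ref{l-Chen}(ii) gives $\psi(t_1)\le(C_1+4n)t_1$. Now apply Lemma \ref{l-Chen}(iii) on $[\e,S]$ and let $\e\to0$. We obtain $\psi\le0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-example}]
First let $n=3$. Let $X$ be the quotient of $(\C^2\setminus0)\times(\C^3\setminus0)$ by the action of $(\C^*)^2$ given by
$$
(\lambda,\mu)\cdot(y;z_0,z_1,z_2)=(\lambda y;\ \mu z_0,\ \mu\lambda^{-1}z_1,\ \mu\lambda^{-3}z_2).
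$$
This is the $\mathbb P^2$-bundle over $\mathbb P^1$ associated with $\mathcal O\oplus\mathcal O(1)\oplus\mathcal O(3)$. Let $\Sigma$ be a fibre, and let $H=\{z_0=0\}$ be the tautological class. Then
$$
\{z_1=0\}\sim H-\Sigma,\qquad\{z_2=0\}\sim H-3\Sigma,\qquad K_X\sim-3H+2\Sigma .
$$
The class $H$ is generated by the sections $z_0$, $z_1y_i$ and $z_2y_iy_jy_k$, and $H+\Sigma$ is ample.

Let $Y\in|2H|$ be defined by a general quadratic form in these sections. By Bertini's theorem, $D=\{z_0z_1=0\}+Y$ has simple normal crossings. Also $K_X+D\sim H+\Sigma$ is ample. For such a pair, $M=X\setminus D$ carries a complete K\"ahler-Einstein metric with negative scalar curvature and bounded curvature, by the theorem of Kobayashi \cite{Ko}.

On $M$ we normalize $z_0=z_1=1$ and write $z=z_2$. Then
$$
M=\{(y,z)\in\C^2\times\C:\ y\ne0,\ Q(y,z)\ne0\},
$$
where $Q$ is a polynomial and $Q(0,z)$ is a nonzero constant. Thus $M=N\setminus\{y=0\}$, where the domain $N=\{Q\ne0\}$ contains the line $\{y=0\}$.

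Being smooth and quasi-projective, $N$ has a complete K\"ahler metric $\omega_0$ with bounded curvature, namely a metric of Poincar\'e type on a normal crossing compactification (see \cite{Ko,LZ}). Lemma \ref{l-remove} completes the proof for $n=3$. For $n>3$, multiply $M$ and $N$ by $n-3$ Poincar\'e discs.
\end{proof}

\appendix

\section{Some basic formulas}

Let $\omega(t)$ be a family of K\"ahler forms, and let $T=\p_t\omega+\Ric(\omega)$. For a real function $F$ with $(1,0)$ gradient $X$, the Bochner formula is
\begin{equation}\label{e-Bochner}
\Box|\p F|^2=-|\nabla\nabla F|^2-|\ddb F|^2-T(X,\bar X)+2\operatorname{Re}\langle\p\Box F,\p F\rangle .
\end{equation}
Let $\theta$ be a fixed K\"ahler form. The Aubin-Yau inequality is
\begin{equation}\label{e-AY}
\Box\log\tr_\theta\omega\le C\tr_\omega\theta+\frac{\tr_\theta T}{\tr_\theta\omega}.
\end{equation}
If $\omega$ solves \eqref{e-NKRF}, the Chern-Lu inequality is
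\begin{equation}\label{e-CL}
\Box\log\tr_\omega\theta\le C\tr_\omega\theta+1 .
\end{equation}
In both, $C$ depends only on $n$ and the curvature of $\theta$ at the point; see \cite{SW}.

\section{Maximum principles}

\begin{lma}\label{l-max}
Let $L$ be the operator associated with an admissible solution of \eqref{e-pen}. Suppose that $\varphi$ is smooth and bounded above on $D\times[t_0,t_1]$, that $\varphi(t_0)\le0$, and that $L\varphi\le0$ where $\varphi>0$. Then $\varphi\le0$.
\end{lma}

\begin{proof}
Since $a\Delta\log a$ is bounded, $L(C-\log a)\ge0$ for a large $C>0$. For $\e>0$, the function $\varphi-\e(C-\log a)$ tends to $-\infty$ at $\p D$. At a positive maximum, $L$ applied to it would be positive, which is impossible. Now let $\e\to0$.
\end{proof}

Part (i) of the next lemma is due to Chen \cite{Chen}. Parts (ii) and (iii) follow from his localization argument, and are proved in \cite[Section 2]{HP}. No curvature bound is required.

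\begin{lma}\label{l-Chen}
Let $\omega(t)$, $t\in(0,S]$, be complete K\"ahler metrics with $\p_t\omega=-\Ric(\omega)$. Let $\varphi$ be smooth on $M\times[t_0,t_1]$, where $0<t_0<t_1\le S$.
\begin{enumerate}
\item[(i)] $\tr_\omega\Ric(\omega)\ge-n/t$.
\item[(ii)] If $c>0$ and $\Box\varphi\le-c\varphi^2$ where $\varphi>0$, then $\varphi\le1/(c(t-t_0))$.
\item[(iii)] If $\varphi$ is bounded above and $\Box\varphi\le0$, then $\varphi\le\sup_M\varphi(t_0)$.
\end{enumerate}
\end{lma}

\begin{thebibliography}{99}

\bibitem{BZ} R. Bamler and Q. S. Zhang, {\it Heat kernel and curvature bounds in Ricci flows with bounded scalar curvature}, Adv. Math. 319 (2017).

\bibitem{Be} R. Berman, {\it From Monge-Amp\`ere equations to envelopes and geodesic rays in the zero temperature limit}, Math. Z. 291 (2019).

\bibitem{Chau} A. Chau, {\it Convergence of the K\"ahler-Ricci flow on noncompact K\"ahler manifolds}, J. Differential Geom. 66 (2004).

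\bibitem{CL} A. Chau and M.-C. Lee, {\it The K\"ahler Ricci flow around complete bounded curvature K\"ahler metrics}, arXiv:1904.02233.

\bibitem{Chen} B.-L. Chen, {\it Strong uniqueness of the Ricci flow}, J. Differential Geom. 82 (2009).

\bibitem{CY} S.-Y. Cheng and S.-T. Yau, {\it On the existence of a complete K\"ahler metric on noncompact complex manifolds and the regularity of Fefferman's equation}, Comm. Pure Appl. Math. 33 (1980).

\bibitem{Chu} J. Chu, {\it $C^{2,\alpha}$ regularities and estimates for nonlinear elliptic and parabolic equations in geometry}, Calc. Var. Partial Differential Equations 55 (2016).

\bibitem{De} J.-P. Demailly, {\it Complex analytic and differential geometry}, online book.

\bibitem{GLS} H. Ge, A. Lin and L. Shen, {\it The K\"ahler-Ricci flow on pseudoconvex domains}, arXiv:1803.07761.

\bibitem{GT} G. Giesen and P. Topping, {\it Existence of Ricci flows of incomplete surfaces}, Comm. Partial Differential Equations 36 (2011).

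\bibitem{Ho} R. Hochard, {\it Short-time existence of the Ricci flow on complete, non-collapsed 3-manifolds with Ricci curvature bounded from below}, arXiv:1603.08726.

\bibitem{HLT} S. Huang, M.-C. Lee and L.-F. Tam, {\it Instantaneously complete Chern-Ricci flow and K\"ahler-Einstein metrics}, arXiv:1902.04017.

\bibitem{HP} S. Huang and Z. Peng, {\it Strong uniqueness for instantaneously complete Chern-Ricci flow}, arXiv:2610.08233.

\bibitem{Ko} R. Kobayashi, {\it K\"ahler-Einstein metric on an open algebraic manifold}, Osaka J. Math. 21 (1984).

\bibitem{LT} M.-C. Lee and L.-F. Tam, {\it Chern-Ricci flows on noncompact complex manifolds}, arXiv:1708.00141.

\bibitem{LZ} J. Lott and Z. Zhang, {\it Ricci flow on quasi-projective manifolds}, Duke Math. J. 156 (2011).

\bibitem{Shi} W.-X. Shi, {\it Ricci flow and the uniformization on complete noncompact K\"ahler manifolds}, J. Differential Geom. 45 (1997).

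\bibitem{ST} M. Simon and P. Topping, {\it Local mollification of Riemannian metrics using Ricci flow, and Ricci limit spaces}, Geom. Topol. 25 (2021).

\bibitem{SW} J. Song and B. Weinkove, {\it An introduction to the K\"ahler-Ricci flow}, in Lecture Notes in Math. 2086, Springer, 2013.

\bibitem{Wa} Y. Wang, {\it Small perturbation solutions for parabolic equations}, Indiana Univ. Math. J. 62 (2013); arXiv:1111.5888.

\bibitem{Yin} H. Yin, {\it Ricci pinching and complete K\"ahler-Einstein metrics}, arXiv:2612.48618.

\bibitem{Cur} {\it K\"ahler-Ricci flow from positive closed currents on noncompact complex manifolds}, preprint, arXiv:2612.49307.

\end{thebibliography}

\end{document}
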